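\documentclass[a4paper,11pt]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{conjecture}{Conjecture}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\R}{\mathbf R}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fX}{\mathfrak X}
\newcommand{\Sm}{S_{\mathrm m}}
\newcommand{\tors}{\mathrm{tors}}
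\newcommand{\ur}{\mathrm{ur}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}

\title{The Mazur--Tate conjecture over multiquadratic fields\\in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E/\Q$ be an elliptic curve, let $\theta_M$ be its modular element of level $M$, and let $r$ be the rank of $E(\Q)$ plus the number of split multiplicative primes dividing $M$. Mazur and Tate conjectured that $\theta_M$ lies in the $r$th power of the augmentation ideal $I$, and that
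\[
\theta_M\equiv\#\Sha(E/\Q)\cdot\Reg_M\pmod{I^{r+1}},
\]
where $\Reg_M$ is the discriminant of their biextension pairing. We prove both assertions in the group ring of every real multiquadratic field, for every $E$ and every $r$. The formula is exact. For $r\ge1$ it involves only the parity of $\#\Sha(E/\Q)$, and we prove it in a form that does not require this group to be finite. This gives the entire $2$-part of the formula at levels composed of primes congruent to $3$ modulo $4$. The proof compares Selmer complexes for $E$ and its quadratic twists, and applies the $2$-converse and the $2$-primary Birch--Swinnerton-Dyer formula only to twists of rank zero. Under explicit hypotheses, both sides are nonzero for infinitely many quadratic fields.
\end{abstract}

\tableofcontents

\section{Introduction and main results}\label{sec:intro}

\subsection{The Mazur--Tate conjecture and notation}
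Mazur and Tate \cite{MT} formulated an analogue of the Birch--Swinnerton-Dyer conjecture in the group ring of a finite abelian extension of $\Q$. An element built from modular symbols replaces the $L$-function, the augmentation filtration replaces the Taylor expansion, and a pairing with values in the Galois group replaces the canonical height.

Let $E/\Q$ be an elliptic curve with newform $f_E=\sum a_ne^{2\pi inz}$, conductor $N$, minimal discriminant $\Delta_E$, N\'eron model $\cE$, and N\'eron differential $\omega_E$. Put
\[
\Omega_E=\int_{E(\R)}|\omega_E|,\qquad \tau=\#E(\Q)_{\tors},\qquad d_2(E)=\dim_{\F_2}\Sel_2(E/\Q).
\]
For a prime $p$, let $E_0(\Q_p)=\cE^0(\Z_p)$, let $E_1(\Q_p)$ be the kernel of reduction, and let $c_p(E)=[E(\Q_p):E_0(\Q_p)]$. Set $\epsilon_p=1$ if $p\nmid N$ and $\epsilon_p=0$ otherwise, so that
\[
n_p(E):=\#\cE^0(\F_p)=p+\epsilon_p-a_p.
\]

For $M\ge1$, write $G_M=(\Z/M\Z)^\times/\{\pm1\}=\Gal(\Q(\mu_M)^+/\Q)$, and let $\sigma_a$ be the class of $a$. The \emph{modular element} is
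\[
\theta_M=\frac12\sum_{a\in(\Z/M\Z)^\times}\Bigl[\frac aM\Bigr]\sigma_a\in\Q[G_M],
\qquad
[x]=\frac{4\pi}{\Omega_E}\operatorname{Re}\int_0^\infty f_E(x+it)\,dt.
\]
In particular, $\theta_1=L(E,1)/\Omega_E$.

Let $S$ be the set of primes dividing $M$, and let $\Sm\subseteq S$ consist of those at which $E$ has split multiplicative reduction. For $p\in\Sm$, fix a Tate uniformization $E(\overline\Q_p)=\overline\Q_p^\times/q_p^{\Z}$. The \emph{extended Mordell--Weil group} and its rank are
\[
A=\Bigl\{(P,(u_p))\in E(\Q)\times\prod_{p\in\Sm}\Q_p^\times:\ u_p\mapsto P\text{ for all }p\Bigr\},
\qquad r=\rank E(\Q)+|\Sm|.
\]

\begin{definition*}
The level $M$ is \emph{admissible} if $p^2\nmid M$ for every $p\in S\setminus\Sm$.
\end{definition*}

These are the levels at which the leading term is predicted. For $\Sm\subseteq T\subseteq S$, let $B_T$ be the kernel, and $j_T$ the order of the cokernel, of
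\begin{equation}\label{eq:BT}
A\longrightarrow\prod_{\ell\notin T}E(\Q_\ell)/E_0(\Q_\ell)\times\prod_{p\in T\setminus\Sm}E(\Q_p)/E_1(\Q_p).
\end{equation}
Suppose $M$ is admissible, and let $M_T$ be its largest divisor supported on $T$. Mazur and Tate construct a pairing
\[
\langle\ ,\ \rangle_T:A\times B_T\longrightarrow G_{M_T},
\]
whose definition we recall in Section~\ref{sec:local}.

Fix a quotient $G$ of $G_M$ and a subring $R\subseteq\Q$ containing $1/\tau$ and the coefficients of $\theta_M$. Let $I$ be the augmentation ideal of $R[G]$, and let $\theta_{M,G}\in R[G]$ be the image of $\theta_M$. Choose compatibly oriented bases $P_1,\ldots,P_r$ of $A$ and $Q_1,\ldots,Q_r$ of $B_T$ modulo torsion. Lift the values of the pairing to $G_M$, project them to $G$, and put
\begin{align}
D_T&=\frac{\det\bigl(\langle P_i,Q_k\rangle_T-1\bigr)_{1\le i,k\le r}}{\#A_{\tors}\,\#(B_T)_{\tors}}\in I^r,\nonumber\\
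\Reg_M&=\sum_{\Sm\subseteq T\subseteq S}(-1)^{|T\setminus\Sm|}\Bigl(\prod_{p\in S\setminus T}(p-1)\Bigr)j_TD_T\in I^r/I^{r+1}.\label{eq:reg}
\end{align}
The product in parentheses kills $\ker(G_M\to G_{M_T})$, so $\Reg_M$ is independent of the lifts. It is the \emph{corrected discriminant} of \cite{MT}.

\begin{conjecture}[Mazur--Tate]
For every $M$, one has $\theta_{M,G}\in I^r$. If $M$ is admissible and $\Sha(E/\Q)$ is finite, then
\begin{equation}\label{eq:conjecture}
\theta_{M,G}\equiv\#\Sha(E/\Q)\cdot\Reg_M\pmod{I^{r+1}}.
\end{equation}
\end{conjecture}

\subsection{Two results in Selmer corank zero}\label{subsec:inputs}
We use the following statements for an arbitrary elliptic curve $C/\Q$. The valuation $v_2$ is normalized by $v_2(2)=1$.
\begin{description}
\item[(C2)] The group $\Sel_{2^\infty}(C/\Q)$ is finite if and only if $L(C,1)\ne0$. In that case $C(\Q)$ and $\Sha(C/\Q)$ are finite.
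\item[(BSD2)] If $L(C,1)\ne0$, then the rational numbers
\begin{equation}\label{eq:BSD}
\frac{L(C,1)}{\Omega_C}\qquad\text{and}\qquad\frac{\#\Sha(C/\Q)\prod_\ell c_\ell(C)}{\#C(\Q)^2}
\end{equation}
have the same $2$-adic valuation.
\end{description}
The consequences of $L(C,1)\ne0$ in (C2) are Kolyvagin's theorem \cite{Kolyvagin}. The converse implication and (BSD2) are the corank-zero case of the main theorem of \cite{OAI2}; see also \cite{BT} for the converse. For the case $r=0$ of \eqref{eq:conjecture}, and nowhere else, we use the equality of the two numbers in \eqref{eq:BSD}, proved in \cite{OAI}.

\subsection{The leading term over multiquadratic fields}
\begin{theorem}\label{thm:main}
Let $E/\Q$ be an elliptic curve, let $F\subseteq\Q(\mu_M)^+$ be a multiquadratic field, and put $G=\Gal(F/\Q)$. Then the Mazur--Tate conjecture holds for $G$.

Moreover, suppose $M$ is admissible and $r\ge1$. Then, whether or not $\Sha(E/\Q)$ is finite,
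\begin{equation}\label{eq:main}
\theta_{M,G}\equiv
\begin{cases}
\Reg_M,&\Sha(E/\Q)[2]=0,\\
0,&\Sha(E/\Q)[2]\ne0
\end{cases}
\pmod{I^{r+1}}.
\end{equation}
\end{theorem}

There is no hypothesis on the rank, the reduction types, the Tamagawa numbers, or the Galois representations of $E$. When $G$ has exponent $2$ and $r\ge1$, the group $I^r/I^{r+1}$ is killed by $2$. The odd part of $\Sha(E/\Q)$ therefore drops out of \eqref{eq:conjecture}, which is why an exact formula is accessible in every rank.

\begin{corollary}\label{cor:two-part}
Suppose the Sylow $2$-subgroup of $G_M$ is elementary abelian, as happens when every prime factor of $M$ is congruent to $3$ modulo $4$. Then the Mazur--Tate conjecture holds for the full group $G=G_M$ whenever $R\supseteq\Z_{(2)}$.
\end{corollary}

We do not prove the conjecture for quotients of $G_M$ having elements of order $4$, nor its odd part for quotients whose order is divisible by an odd prime.

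\subsection{Orders of vanishing and the $2$-Selmer group}
The order of vanishing obeys a bound stronger than the conjectured one.

\begin{theorem}\label{thm:vanishing}
Assume $E(\Q)[2]=0$, and let $M\ge1$ be arbitrary. For every character $\chi$ of $G_M$ of order $2$,
\[
v_2\bigl(\chi(\theta_M)\bigr)\ge d_2(E)+|\Sm|.
\]
If $r\ge1$ and $G$ has exponent $2$, then $\theta_{M,G}\in I^{d_2(E)+|\Sm|}$.
\end{theorem}

The next result shows that this bound is attained. In particular, \eqref{eq:main} does not reduce to $0=0$.

\begin{theorem}\label{thm:sharp}
Assume that $\Gal(\Q(E[2])/\Q)\simeq S_3$, that $-\Delta_E$ is not a square, and that all Tamagawa numbers of $E$ are odd. There are infinitely many positive fundamental discriminants $d$ prime to $2N$ whose quadratic characters $\chi_d$ satisfy
\[
v_2\bigl(\chi_d(\theta_d)\bigr)=d_2(E).
\]
If also $\rank E(\Q)\ge1$, $\Sha(E/\Q)[2]=0$, and $2\notin R^\times$, then both sides of \eqref{eq:main} are nonzero for $M=d$ and $F=\Q(\sqrt d)$.
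\end{theorem}

Theorem~\ref{thm:main} is proved for admissible levels in Section~\ref{sec:leading}. The remaining levels and the other three statements are treated in Section~\ref{sec:order}.

\subsection{Relation to previous work}
Ota \cite{Ota} derives the bound by the Mordell--Weil rank from Kato's Euler system, for a restricted set of levels and after inverting a set of primes that contains $2$. Burns--Kurihara--Sano \cite{BKS} relate the leading term to a conjecture on derivatives of that Euler system. Bullach--Honnor \cite{BH} obtain a substantial part of the conjectures of \cite{MT} through the equivariant Tamagawa number conjecture, again away from a set of primes that contains $2$. For curves of prime conductor, de Shalit \cite{deShalit} proves cases of the formula involving one Tate period. Castella--Sano \cite{CS} prove the $p$-part of Darmon's analogous formula for Heegner points at good ordinary split primes. We know of no earlier theorem, apart from numerical verifications, that gives the exact congruence \eqref{eq:conjecture} with nonzero leading term for curves over $\Q$ of rank at least two.

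The principle of deducing a refined formula from the classical one over cyclic subfields is older. Gross \cite{Gross} uses it for his refined class number formula in quadratic extensions. Tan \cite{Tan} uses it to establish part of the Mazur--Tate conjecture, assuming the Birch--Swinnerton-Dyer conjecture for $E$ over the base field and over auxiliary cyclic extensions. That assumption is open when $\rank E(\Q)\ge2$. For $r\ge1$, our argument needs the formula only for twists of rank zero, and it allows even Tamagawa numbers and reductions with points of order two. For Heegner points, Sun \cite{Sun} identifies a Kolyvagin derivative modulo $2$ with a point on a quadratic twist and evaluates it by the $2$-primary Birch--Swinnerton-Dyer formula.

The complexes in Section~\ref{sec:complex} are a version of Nekov\'a\v r's Selmer complexes \cite{Nekovar}, with groups of points as coefficients. The description of heights by norms and connecting homomorphisms goes back to Schneider \cite{Schneider}, Bertolini--Darmon \cite{BD}, and Nekov\'a\v r. We prove the required comparison at $2$ directly. Theorem~\ref{thm:sharp} uses the twisting method of Mazur--Rubin \cite{MR}.

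\paragraph{Outline of the proof.}
For $G$ of exponent $2$, the augmentation filtration is detected by the $2$-adic valuations of character values. It therefore suffices to show that $v_2(\chi(\theta_M))\ge r$ for each quadratic character $\chi$, and to decide when equality holds. We attach cohomology groups $H^i_+$ to $E$ and $H^i_-$ to its twist by $\chi$. By (BSD2), the order of $H^1_-$ gives the valuation of a modified twisted $L$-value, which is congruent to $\pm\chi(\theta_M)$ modulo $2^{r+1}$. The two filtrations of the regular representation of a group of order two yield maps
\[
A/2A\longrightarrow H^1_-\longrightarrow H^2_+\longrightarrow\Hom(B_S,\Q_2/\Z_2).
\]
Their composite is $\chi\circ\langle\ ,\ \rangle_S$. A diagram chase then shows that the valuation is exactly $r$ if and only if $\Sha(E/\Q)[2]=0$, the integer $j_S$ is odd, and this pairing is nondegenerate modulo $2$.

\section{Local splittings and the Mazur--Tate pairing}\label{sec:local}

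\subsection{Duality for elliptic curves}
Let $\cP$ be the Poincar\'e biextension of $(E,E)$ by $\Gm$. For a point $Q$ of $E$, its restriction to $E\times\{Q\}$ is an extension
\begin{equation}\label{eq:XQ}
0\longrightarrow\Gm\longrightarrow X_Q\longrightarrow E\longrightarrow0.
\end{equation}
We use the following standard facts, for $E$ and for its twists.
\begin{description}
\item[(D1)] The connecting maps of \eqref{eq:XQ} define the Tate pairing $H^1(\Q_v,E)\times E(\Q_v)\to\Q/\Z$. It identifies $H^1(\Q_v,E)$ with the group of continuous finite-order characters of $E(\Q_v)$. For finite $v$, one has $H^2(\Q_v,E)=0$ \cite[Chapter I, \S3]{Milne}.
\item[(D2)] The $\Gal(\Q_\ell^{\ur}/\Q_\ell)$-module $E_0(\Q_\ell^{\ur})$ has no cohomology in positive degrees, and $H^1(\Q_\ell^{\ur}/\Q_\ell,E(\Q_\ell^{\ur}))$ has order $c_\ell(E)$ \cite[Proposition I.3.8 and its proof]{Milne}.
\item[(D3)] The map $H^2(\Q,E)\to H^2(\R,E)$ is injective \cite[Corollary I.6.24]{Milne}.
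\item[(D4)] If $\Sha(E/\Q)[2^\infty]$ is finite, the sequence
\[
0\to\Sha(E/\Q)\to H^1(\Q,E)\to\bigoplus_vH^1(\Q_v,E)\to\Hom(E(\Q),\Q/\Z)
\]
is exact on $2$-primary parts \cite[Theorem I.6.13 and Remark I.6.14]{Milne}.
\end{description}

\subsection{The local data and the pairing}
Fix $\Sm\subseteq T\subseteq S$. To each place $v$, attach a Galois extension $F_v/\Q_v$, two $\Gal(F_v/\Q_v)$-modules $\fA_v$ and $U_v\subseteq F_v^\times$, and a group $\fB_v$, as follows.
\begin{center}
\begin{tabular}{@{}lllll@{}}
\toprule
Place & $F_v$ & $\fA_v$ & $\fB_v$ & $U_v$\\
\midrule
$\infty$ & $\R$ & $E(\R)$ & $E(\R)$ & $\R^\times$\\
$\ell\notin T$ & $\Q_\ell^{\ur}$ & $E(F_\ell)$ & $E_0(\Q_\ell)$ & $\mathcal O_{F_\ell}^\times$\\
$p\in T\setminus\Sm$ & $\overline\Q_p$ & $E(F_p)$ & $E_1(\Q_p)$ & $1+\mathfrak m_{F_p}$\\
$p\in\Sm$ & $\overline\Q_p$ & $F_p^\times$ & $\Q_p^\times$ & $1$\\
\bottomrule
\end{tabular}
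\end{center}
There are natural maps $\fA_v\to E(F_v)$ and $\fB_v\to E(\Q_v)$, given in the last row by Tate uniformization. For $b\in\fB_v$, write $X_b$ for the extension attached to the image of $b$. An element $P\in A$ has Galois-invariant components $P_v\in\fA_v$, and an element $Q\in B_T$ has components $Q_v\in\fB_v$.

The next lemma recalls the canonical splittings of \cite{MT83,MT}.

\begin{lemma}\label{lem:splitting}
For $b\in\fB_v$, there is a canonical Galois-equivariant homomorphism
\[
s_{v,b}:\fA_v\longrightarrow X_b(F_v)/U_v
\]
lifting $\fA_v\to E(F_v)$ and additive in $b$. Its values on Galois-invariant elements are represented by points of $X_b(\Q_v)$. For $p\in\Sm$ and $b=q_p$, one has $X_b=E\times\Gm$, and the second coordinate of $s_{p,b}(u)$ is $u^{\pm1}$.
\end{lemma}
\begin{proof}
At infinity, $X_b(\R)/\R^\times=E(\R)$. For $\ell\notin T$, the biextension extends canonically to $(\cE,\cE^0)$ \cite[Expos\'e VIII, \S7]{SGA7}. Its integral points above a given pair form one coset of $U_\ell$, and these cosets define the splitting.

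Let $p\in T\setminus\Sm$, and let $P\in E(F')$ for a finite extension $F'/\Q_p$. Restrict the extension $\cP|_{\{P\}\times E}(F')$ to the pro-$p$ group $E_1(\Q_p)\subseteq E_0(F')$. Its integral points, taken modulo $1+\mathfrak m_{F'}$, form an extension of $E_1(\Q_p)$ by a finite group of order prime to $p$. This extension has a continuous splitting. There is no nontrivial continuous homomorphism from a pro-$p$ group to $F'^\times/(1+\mathfrak m_{F'})$, so a continuous splitting modulo $1+\mathfrak m_{F'}$ is unique. Uniqueness gives independence of $F'$, Galois equivariance, and additivity in $P$.

For $p\in\Sm$, the biextension $\cP$ is the quotient of the trivial biextension of $(\Gm,\Gm)$ by the relations
\[
(u,b,c)\sim(q_pu,b,cb^{\pm1}),\qquad (u,b,c)\sim(u,q_pb,cu^{\pm1}),
\]
where the common sign depends on conventions. Take $s_{p,b}(u)$ to be the class of $(u,b,1)$. The last assertion follows from the second relation.
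\end{proof}

\begin{definition}\label{def:pairing}
Let $P\in A$ and $Q\in B_T$. Choose $x\in X_Q(\Q)$ above $P$, and representatives $x_v\in X_Q(\Q_v)$ of $s_{v,Q_v}(P_v)$, with $x_v=x$ for almost all $v$. Then $\langle P,Q\rangle_T\in G_{M_T}$ is the Artin symbol of the id\`ele $(x/x_v)_v$.
\end{definition}

This is independent of $x$ by reciprocity, and of the $x_v$ because the Artin map to $G_{M_T}$ kills each $U_v\cap\Q_v^\times$. A change of sign convention inverts the pairing, which has no effect in a quotient of exponent $2$.

\subsection{Cohomology of the local modules}
From here until the end of Section~\ref{subsec:values}, assume
\begin{equation}\label{eq:standing}
E(\Q)[2]=0,\qquad 2\notin T\setminus\Sm.
\end{equation}
\emph{All cohomology groups are tensored with $\Z_{(2)}$.} For a $\Gal(F_v/\Q_v)$-module $W$, abbreviate $H^i(F_v/\Q_v,W)$ to $H^i(W)$.

\begin{lemma}\label{lem:local}
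For every place $v$:
\begin{enumerate}
\item[(a)] $H^i(U_v)=0$ for $i\ge1$.
\item[(b)] The map $H^0(\fA_v)\to H^0(\Q_v,E)$ is surjective. The map $H^1(\fA_v)\to H^1(\Q_v,E)$ is injective, and its image is the annihilator of the image of $\fB_v$.
\item[(c)] $H^2(\fA_v)=0$ if $v\notin\Sm$.
\end{enumerate}
\end{lemma}
\begin{proof}
At infinity the Galois group is trivial, and (b) follows from (D1).

Let $\ell\notin T$. Units of unramified extensions are cohomologically trivial, giving (a). The component group is finite, so (c) follows from (D2). Inflation is injective on $H^1$. For $b\in\fB_\ell$, Lemma~\ref{lem:splitting} shows that the connecting map of $X_b$ on $H^1(\fA_\ell)$ factors through $H^2(U_\ell)=0$. Hence the image of $H^1(\fA_\ell)$ annihilates $E_0(\Q_\ell)$. By (D1) and (D2), it has the same order as the full annihilator.

Let $p\in T\setminus\Sm$. Since $p$ is odd, $U_p$ is uniquely $2$-divisible, giving (a). Every character of $2$-power order kills the pro-$p$ group $E_1(\Q_p)$. Thus (b) and (c) follow from (D1).

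For $p\in\Sm$, use Hilbert's Theorem~90 and surjectivity of $\Q_p^\times\to E(\Q_p)$.
\end{proof}

\section{Selmer complexes and the height pairing modulo two}\label{sec:complex}
Fix a real quadratic field $K=\Q(\sqrt d)$, with fundamental discriminant $d$ dividing $M_T$ and character $\chi$. Write $\chi_v$ for the local components of $\chi$, and $E^d$ for the twist of $E$. Let $g$ generate $\Gal(K/\Q)$, put $\Lambda=\Z[\Gal(K/\Q)]$, and let $\Z^-$ denote $\Z$ with $g$ acting by $-1$. There are exact sequences
\begin{align}
0\longrightarrow\Z^-\xrightarrow{\,1-g\,}\Lambda\longrightarrow\Z\longrightarrow0,\label{eq:first}\\
0\longrightarrow\Z\xrightarrow{\,1+g\,}\Lambda\longrightarrow\Z^-\longrightarrow0.\label{eq:second}
\end{align}
Both composites $\Z\to\Lambda\to\Z$ and $\Z^-\to\Lambda\to\Z^-$ are multiplication by $2$. Since $\sqrt d\in F_v$ for every $v$, the group $\Gal(F_v/\Q_v)$ acts on these three lattices.

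\subsection{Definition and low-degree cohomology}
For $Q\in B_T$, put
\[
\fX_{Q,v}=\{(x,u)\in X_Q(F_v)\times\fA_v:\ x\in s_{v,Q_v}(u)\}.
\]
This is an extension of $\fA_v$ by $U_v$. Let $Y$ be $\Gm$, $X_Q$, or $E$, and let $Y_v$ be $U_v$, $\fX_{Q,v}$, or $\fA_v$, respectively. Fix embeddings $\overline\Q\hookrightarrow\overline\Q_v$, and write $C^i$ for continuous cochains.

\begin{definition}
For $L\in\{\Z,\Lambda,\Z^-\}$, let $\mathcal C^i(Y,L)$ consist of the triples $(y,(y_v),(z_v))$ with
\[
y\in C^i(\Q,Y(\overline\Q)\otimes L),\quad
y_v\in C^i(F_v/\Q_v,Y_v\otimes L),\quad
z_v\in C^{i-1}(\Q_v,Y(\overline\Q_v)\otimes L),
\]
such that $y_v$ maps to $\loc_vy$ and $z_v=0$ for almost all $v$. The differential is
\[
(y,(y_v),(z_v))\longmapsto\bigl(\mathrm dy,(\mathrm dy_v),(\loc_vy-y_v-\mathrm dz_v)\bigr).
\]
Write $H^i(Y,L)$ for the cohomology of this complex, tensored with $\Z_{(2)}$. Put
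\[
H^i_+=H^i(E,\Z),\qquad H^i_K=H^i(E,\Lambda),\qquad H^i_-=H^i(E,\Z^-).
\]
\end{definition}

A continuous global cochain is unramified and takes integral values at almost all places, so it comes from $Y_v\otimes L$ there. The construction is therefore exact in $L$. It also takes \eqref{eq:XQ} to a short exact sequence of complexes. Denote the connecting maps for \eqref{eq:first}, \eqref{eq:second}, and \eqref{eq:XQ} by $\beta$, $\beta'$, and $\partial_Q$.

For $i\ge1$, almost all $H^i(Y_v\otimes L)$ vanish. The mapping-cone description gives a long exact sequence
\begin{equation}\label{eq:cone}
\begin{aligned}
\bigoplus_vH^{i-1}(\Q_v,Y\otimes L)&\xrightarrow{\ \iota\ }H^i(Y,L)
\longrightarrow H^i(\Q,Y\otimes L)\oplus\bigoplus_vH^i(Y_v\otimes L)\\
&\longrightarrow\bigoplus_vH^i(\Q_v,Y\otimes L)\xrightarrow{\ \iota\ }\cdots\qquad(i\ge1).
\end{aligned}
\end{equation}
For $Y=E$ and $i=1$, the image of the first map is
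\begin{equation}\label{eq:coker0}
\coker\Bigl(H^0(\Q,E\otimes L)\longrightarrow\bigoplus_{p\in\Sm}\coker\bigl(H^0(\fA_p\otimes L)\to H^0(\Q_p,E\otimes L)\bigr)\Bigr).
\end{equation}
The inner cokernels are finite, since they embed in $H^1(\Q_p,q_p^\Z\otimes L)$. Hence $H^1(E,L)$ is a $2$-primary torsion group. The group $H^0(E,L)$ consists of global points of $E\otimes L$ together with lifts to $H^0(\fA_p\otimes L)$ for $p\in\Sm$. It is finitely generated over $\Z_{(2)}$. Finally, the maps $\iota$, $\beta$, and $\beta'$ commute with $\partial_Q$ up to sign, and $\iota$ commutes with $\beta$ and $\beta'$ up to sign.

\begin{lemma}\label{lem:low}
\begin{enumerate}
\item[(a)] One has $H^0_+=A\otimes\Z_{(2)}$ and $\Sha(E/\Q)[2^\infty]\subseteq H^1_+$.
\item[(b)] The group $H^1_+$ vanishes if and only if $\Sha(E/\Q)[2]=0$ and $j_T$ is odd.
\end{enumerate}
\end{lemma}
\begin{proof}
The description of $H^0_+$ is the definition of $A$. By \eqref{eq:cone} and Lemma~\ref{lem:local}(b), $H^1_+$ is the group of classes in $H^1(\Q,E)$ whose localizations lie in the images of the $H^1(\fA_v)$. This proves (a).

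Suppose $\Sha(E/\Q)[2]=0$. Then (D4) and Lemma~\ref{lem:local}(b) identify $H^1_+$ with the group of characters of $2$-power order of the target of \eqref{eq:BT} that vanish on the image of $A$. This group is trivial exactly when $j_T$ is odd.
\end{proof}

\subsection{The trace map and comparison of pairings}
Apply \eqref{eq:cone} to $\Gm$. Lemma~\ref{lem:local}(a), the vanishing of $H^3(\Q,\Gm)$, and the reciprocity sequence for $\Br(\Q)$ show that the sum of local invariants induces an isomorphism
\[
\inv:H^3(\Gm,\Z)\xrightarrow{\ \sim\ }\Q_2/\Z_2.
\]

\begin{proposition}\label{prop:duality}
Suppose $\Sha(E/\Q)[2^\infty]$ is finite. If $\eta\in H^2_+$ satisfies $\inv(\partial_Q\eta)=0$ for every $Q\in B_T$, then $\eta=0$.
\end{proposition}
\begin{proof}
Represent $\eta$ by a cocycle $(y,(y_v),(z_v))$. Fix $p\in\Sm$, and let $Q\in B_T$ be the element above $0\in E(\Q)$ with component $q_p$ at $p$ and trivial components elsewhere. Then $X_Q=E\times\Gm$, and the splittings away from $p$ are trivial. Lift the cocycle using the trivial splitting in every component except $y_p$, where we use $s_{p,q_p}$. By Lemma~\ref{lem:splitting}, the differential of the lift has a single nonzero component, namely $\pm y_p\in C^2(\Q_p,\Gm)$. Therefore
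\[
\inv(\partial_Q\eta)=\pm\inv_p[y_p].
\]
It follows that $[y_p]=0$ for every $p\in\Sm$.

The other classes $[y_v]$ vanish by Lemma~\ref{lem:local}(c). In particular $[y]$ is trivial at infinity, so $[y]=0$ by (D3). Thus $\eta=\iota(w)$ for some $w\in\bigoplus_vH^1(\Q_v,E)$.

By (D1), $\inv(\partial_Q\iota(w))$ is, up to sign, the sum of the Tate pairings of the $w_v$ with $Q$. Hence the character of $E(\Q)$ defined by $w$ kills the image of $B_T$. It therefore extends to a character of $2$-power order of the finite target of \eqref{eq:BT}. By Lemma~\ref{lem:local}(b), this extension is given by an element $w'$ in the image of $\bigoplus_vH^1(\fA_v)$. Now $w-w'$ annihilates $E(\Q)$, so it comes from $H^1(\Q,E)$ by (D4). Exactness of \eqref{eq:cone} gives $\iota(w)=0$.
\end{proof}

Define $h_\chi:A/2A\times B_T/2B_T\to\F_2$ by
\[
\chi(\langle P,Q\rangle_T)=(-1)^{h_\chi(P,Q)}.
\]
The torsion subgroup of $A$ embeds in $E(\Q)_{\tors}$, which has odd order. Thus $A/2A$ and $B_T/2B_T$ both have dimension $r$.

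\begin{proposition}\label{prop:comparison}
For $P\in A$ and $Q\in B_T$,
\[
\inv\bigl(\partial_Q\beta'\beta P\bigr)=\tfrac12h_\chi(P,Q)\quad\text{in }\Q_2/\Z_2.
\]
\end{proposition}
\begin{proof}
The points $x$ and $x_v$ of Definition~\ref{def:pairing} give a lift of $P$ to $\mathcal C^0(X_Q,\Z)$. Taking its differential shows that
\[
\partial_QP=\pm\iota\bigl((x/x_v)_v\bigr)\in H^1(\Gm,\Z).
\]
Splicing \eqref{eq:second} and \eqref{eq:first} gives the sequence
\[
0\longrightarrow\Z\longrightarrow\Lambda\xrightarrow{\,1-g\,}\Lambda\longrightarrow\Z\longrightarrow0.
\]
It represents the nonzero class of $H^2(K/\Q,\Z)$, which is the coboundary $\delta\chi$ of $\chi$ viewed as a character with values in $\frac12\Z/\Z$. On local cohomology, $\beta'\beta$ is consequently cup product with $\delta\chi$. For $u\in\Q_v^\times$, local class field theory gives $\inv_v(u\cup\delta\chi)=0$ if $\chi_v(u)=1$, and $\inv_v(u\cup\delta\chi)=\frac12$ otherwise \cite[Chapter XIV, \S1]{Serre}. Hence
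\[
\inv\bigl(\partial_Q\beta'\beta P\bigr)
=\pm\inv\bigl(\beta'\beta\,\partial_QP\bigr)
=\pm\sum_v\inv_v\bigl((x/x_v)\cup\delta\chi\bigr)
=\tfrac12h_\chi(P,Q).
\]
The signs are immaterial in $\frac12\Z/\Z$.
\end{proof}

\section{Descent from the quadratic field}\label{sec:descent}
Sequences \eqref{eq:first} and \eqref{eq:second} give exact sequences
\begin{gather}
0\to H^0_-\to H^0_K\to H^0_+\xrightarrow{\ \beta\ }H^1_-\to H^1_K\to H^1_+,\label{eq:les1}\\
0\to H^0_+\to H^0_K\to H^0_-\to H^1_+\to H^1_K\to H^1_-\xrightarrow{\ \beta'\ }H^2_+.\label{eq:les2}
\end{gather}
Each composite $H^i_\pm\to H^i_K\to H^i_\pm$ is multiplication by $2$. In particular, $\beta$ factors through $A/2A$.

\begin{proposition}\label{prop:lower}
If $H^0_-=0$, then $\beta$ is injective on $A/2A$, and
\[
\#H^1_-\ge2^r\cdot\#H^1_+[2]\ge2^{d_2(E)+|\Sm|}.
\]
\end{proposition}
\begin{proof}
By \eqref{eq:les2}, the map $H^0_+\to H^0_K$ is an isomorphism. The image of $H^0_K\to H^0_+$ is therefore $2H^0_+$, and \eqref{eq:les1} gives the first assertion.

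Sequence \eqref{eq:les2} also shows that $H^1_+\to H^1_K$ is injective. This map sends $H^1_+[2]$ into
\[
\ker(H^1_K\to H^1_+)\simeq H^1_-/\beta(A).
\]
This proves the first inequality. The second follows from Lemma~\ref{lem:low}(a) and the identity $d_2(E)=\rank E(\Q)+\dim_{\F_2}\Sha(E/\Q)[2]$.
\end{proof}

\begin{proposition}\label{prop:equality}
The following conditions are equivalent.
\begin{enumerate}
\item[(i)] $H^0_-=0$ and $\#H^1_-=2^r$.
\item[(ii)] $\Sha(E/\Q)[2]=0$, the integer $j_T$ is odd, and $h_\chi$ is nondegenerate.
\end{enumerate}
\end{proposition}
\begin{proof}
Assume (i). Proposition~\ref{prop:lower} gives $H^1_+=0$ and $\beta:A/2A\xrightarrow{\sim}H^1_-$. Lemma~\ref{lem:low}(b) yields the first two conditions in (ii). Sequence \eqref{eq:les1} now gives $H^1_K=0$, so $\beta'$ is injective by \eqref{eq:les2}. Thus $\beta'\beta$ is injective on $A/2A$. By Propositions~\ref{prop:duality} and \ref{prop:comparison}, the left kernel of $h_\chi$ is zero. The two spaces being paired have equal dimension, so $h_\chi$ is nondegenerate.

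Assume (ii). Then $H^1_+=0$, and $\beta'\beta$ is injective on $A/2A$ by Proposition~\ref{prop:comparison}. In particular $\ker\beta=2H^0_+$. By \eqref{eq:les1}, $H^0_K$ is therefore the sum of the images of $H^0_+$ and $H^0_-$. By \eqref{eq:les2}, it surjects onto $H^0_-$. This surjection kills the image of $H^0_+$ and induces multiplication by $2$ on $H^0_-$. Hence $H^0_-=2H^0_-$, and Nakayama's lemma gives $H^0_-=0$.

Since $H^1_+=0$, the map $H^1_-\to H^1_K$ is surjective and the map $H^1_K\to H^1_-$ is injective. Their composite is multiplication by $2$, so
\[
H^1_-[2]=\beta(A),\qquad 2H^1_-=\ker\beta'.
\]
These two subgroups intersect trivially, because $\beta'\beta$ is injective on $A/2A$. A $2$-primary torsion group with no element of order two is zero, so $2H^1_-=0$. Therefore $H^1_-=\beta(A)$ has order $2^r$.
\end{proof}

\section{Twisted $L$-values and the leading-term formula}\label{sec:leading}

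\subsection{The order of the twisted Selmer group}\label{subsec:values}
Put $L(E,\chi,s)=\sum a_n\chi(n)n^{-s}$. This is $L(E^d,s)$ with the Euler factors at the primes dividing $d$ removed. Birch's formula reads
\begin{equation}\label{eq:birch}
\chi(\theta_d)=\frac{\sqrt d\,L(E,\chi,1)}{\Omega_E}.
\end{equation}
Identify $E^d$ with $E$ over $K$. The differential $\omega_d=\omega_E/\sqrt d$ on $E^d$ is defined over $\Q$, has real period $\Omega_E/\sqrt d$, and is minimal at every prime not dividing $d$. For $p\mid d$, put
\begin{equation}\label{eq:mu}
\mu_p=\int_{E^d(\Q_p)}|\omega_d|_p=\Bigl|\frac{\omega_d}{\omega_{E^d}}\Bigr|_p\frac{c_p(E^d)\,n_p(E^d)}p.
\end{equation}
Here $n_p(E^d)/p$ is the reciprocal of the Euler factor at $s=1$. Since $E^d(\Q)[2]=0$, the product formula and (BSD2) give
\begin{equation}\label{eq:twisted-BSD}
v_2\bigl(\chi(\theta_d)\bigr)=v_2\Bigl(\#\Sha(E^d/\Q)\prod_{\ell\nmid d}c_\ell(E^d)\prod_{p\mid d}\mu_p\Bigr)
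\qquad\text{if }L(E^d,1)\ne0.
\end{equation}
Define the modified value
\begin{equation}\label{eq:ZT}
Z_T=\chi(\theta_d)\prod_{\substack{p\in\Sm\\p\nmid d}}(1-\chi(p))\prod_{\substack{p\in T\setminus\Sm\\p\nmid d}}n_p(E^d).
\end{equation}

\begin{proposition}\label{prop:order}
One has $Z_T\ne0$ if and only if $H^0_-=0$ and $H^1_-$ is finite. In that case $\#H^1_-=2^{v_2(Z_T)}$.
\end{proposition}
\begin{proof}
Note that $Z_T\ne0$ exactly when $L(E^d,1)\ne0$ and $\chi_p\ne1$ for all $p\in\Sm$.

Suppose first that $H^0_-=0$ and $H^1_-$ is finite. If $\chi_p=1$ for some $p\in\Sm$, then $q_p$ gives a nonzero element of $H^0_-$, a contradiction. The inner cokernels in \eqref{eq:coker0} are finite, so a subgroup of finite index in $E^d(\Q)$ lifts to $H^0_-$. Hence $E^d(\Q)$ is finite. By \eqref{eq:cone}, $\Sha(E^d/\Q)[2^\infty]$ lies in the image of $H^1_-$ and is also finite. Now (C2) gives $L(E^d,1)\ne0$.

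Conversely, suppose $Z_T\ne0$. Then $E^d(\Q)$ is finite of odd order, and $H^0(\Q_p,\Z^-)=0$ for $p\in\Sm$. Thus $H^0_-=0$. By (D4), the map $H^1(\Q,E^d)\to\bigoplus_vH^1(\Q_v,E^d)$ is surjective with kernel $\Sha(E^d/\Q)[2^\infty]$. Equations \eqref{eq:cone} and \eqref{eq:coker0} therefore give
\begin{equation}\label{eq:count}
\#H^1_-=\#\Sha(E^d/\Q)[2^\infty]\prod_v\lambda_v,
\end{equation}
where
\[
\lambda_v=\#H^1(\fA_v\otimes\Z^-)\cdot\#\coker\bigl(H^0(\fA_v\otimes\Z^-)\to H^0(\Q_v,E^d)\bigr).
\]
We compare $\lambda_v$ with the local factors in \eqref{eq:twisted-BSD} and \eqref{eq:ZT}.

At infinity, $\lambda_\infty=1$. For $\ell\notin T$, (D2) shows that $\lambda_\ell$ is the $2$-part of $c_\ell(E^d)$.

For $p\in T\setminus\Sm$, (D1) shows that $\lambda_p$ is the $2$-part of $c_p(E^d)n_p(E^d)$, because $p$ is odd. If $p\mid d$, this is also the $2$-part of $\mu_p$, by \eqref{eq:mu}.

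For $p\in\Sm$, the connecting map of \eqref{eq:first} identifies $H^1(\Q_p,\Gm\otimes\Z^-)$ with $\Q_p^\times/\ker\chi_p$, which has order two. The cokernel occurring in $\lambda_p$ is the kernel of
\[
\Z/2\Z=H^1(\Q_p,q_p^\Z\otimes\Z^-)\longrightarrow\Q_p^\times/\ker\chi_p,\qquad1\longmapsto q_p.
\]
Hence $\lambda_p=4$ if $\chi_p(q_p)=1$, and $\lambda_p=2$ otherwise. If $p\mid d$, this equals $\mu_p$ by Lemma~\ref{lem:volume}. If $p\nmid d$, then $\chi(p)=-1$ and $E^d$ has nonsplit multiplicative reduction. Its Tamagawa number is $2$ or $1$ according as $\ord_p(q_p)$ is even or odd. Thus $\lambda_p=(1-\chi(p))c_p(E^d)$.

Substituting these values in \eqref{eq:count} proves the proposition.
\end{proof}

Combining Propositions~\ref{prop:lower}, \ref{prop:equality}, and \ref{prop:order} gives the following statement, in which $v_2(0)=\infty$.

\begin{corollary}\label{cor:ZT}
One has $v_2(Z_T)\ge d_2(E)+|\Sm|\ge r$. Moreover, $v_2(Z_T)=r$ if and only if $\Sha(E/\Q)[2]=0$, the integer $j_T$ is odd, and $h_\chi$ is nondegenerate.
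\end{corollary}

\subsection{Norm relations and the augmentation filtration}
Let $\chi$ be an even character with $\chi^2=1$ and conductor $d$, and let $n$ be a multiple of $d$. The Hecke relation
\[
a_p[x]=\sum_{b=0}^{p-1}\Bigl[\frac{x+b}p\Bigr]+\epsilon_p[px]
\]
gives
\begin{equation}\label{eq:norm}
\chi(\theta_{np})=
\begin{cases}
\bigl(a_p-(1+\epsilon_p)\chi(p)\bigr)\chi(\theta_n),&p\nmid n,\\[2pt]
a_p\chi(\theta_n)-\epsilon_p\dfrac{\phi(n)}{\phi(n/p)}\chi(\theta_{n/p}),&p\mid n.
\end{cases}
\end{equation}
Here $\phi$ is Euler's function, and the last term is omitted when $d\nmid n/p$. For $p\nmid d$, one has $n_p(E^d)=p+\epsilon_p-\chi(p)a_p$, and hence
\begin{equation}\label{eq:euler}
a_p-(1+\epsilon_p)\chi(p)=\chi(p)\bigl(p-1-n_p(E^d)\bigr).
\end{equation}

\begin{lemma}\label{lem:filtration}
Let $G$ have exponent $2$, and let $n\ge1$. An element $\theta\in I$ belongs to $I^n$ if and only if $\chi(\theta)\in2^nR$ for every character $\chi$ of $G$. Moreover, $2I^n\subseteq I^{n+1}$.
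\end{lemma}
\begin{proof}
Choose a basis $g_1,\ldots,g_k$ of $G$. For $J\subseteq\{1,\ldots,k\}$, put $t_J=\prod_{i\in J}(g_i-1)$. These elements form an $R$-basis of $R[G]$. Since $(g_i-1)^2=-2(g_i-1)$, the ideal $I^n$ has basis
\[
2^{\max\{n-|J|,0\}}t_J\qquad(J\ne\varnothing).
\]
This proves the last assertion and the necessity of the condition on characters.

For sufficiency, write $\theta=\sum_Jb_Jt_J$, with $b_\varnothing=0$. Let $\chi_J$ be the character taking the value $-1$ on exactly those $g_i$ with $i\in J$. Then $\chi_J(\theta)=\sum_{J'\subseteq J}(-2)^{|J'|}b_{J'}$. M\"obius inversion gives
\[
(-2)^{|J|}b_J=\sum_{J'\subseteq J}(-1)^{|J\setminus J'|}\chi_{J'}(\theta)\in2^nR.
\]
Thus $b_J\in2^{\max\{n-|J|,0\}}R$, as required.
\end{proof}

\subsection{Proof of the leading-term formula}\label{subsec:proof}
\begin{proof}[Proof of Theorem~\ref{thm:main} for admissible $M$]
Suppose first that $r=0$ and that $\Sha(E/\Q)$ is finite. Counting orders in \eqref{eq:BT} gives $j_TD_T=\tau^{-2}\prod_\ell c_\ell(E)\prod_{p\in T}n_p(E)$. Hence
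\[
\Reg_M=\frac{\prod_\ell c_\ell(E)}{\tau^2}\prod_{p\in S}\bigl(p-1-n_p(E)\bigr).
\]
By \eqref{eq:norm} and \eqref{eq:euler}, the augmentation of $\theta_M$ is $L(E,1)/\Omega_E$ times the same product over $S$. Thus \eqref{eq:conjecture} follows from (C2) and the exact formula of \cite{OAI}.

Now let $r\ge1$. The augmentation of $\theta_M$ is zero. This follows from (C2) if $E(\Q)$ is infinite, and from the factor $a_p-1=0$ in \eqref{eq:norm} if $\Sm\ne\varnothing$. If $2\in R^\times$, then $I^n=I$ for all $n\ge1$ by Lemma~\ref{lem:filtration}, and there is nothing more to prove. We may therefore assume $2\notin R^\times$, so that $\tau$ is odd. Since $I^r/I^{r+1}$ is killed by $2$, formula \eqref{eq:main} implies \eqref{eq:conjecture}. It also implies $\theta_{M,G}\in I^r$.

We next reduce to the case $2\notin S\setminus\Sm$. Otherwise $M=2M'$ with $M'$ odd, and $G_M=G_{M'}$. By \eqref{eq:norm} and \eqref{eq:euler}, $\theta_{M,G}$ is the product of $\theta_{M',G}$ and an element of $\Z[G]$ with augmentation $1-n_2(E)$. For $2\notin T$, the pairing on $A\times B_{T\cup\{2\}}$ is the restriction of the pairing on $A\times B_T$, because $1+2\Z_2=\Z_2^\times$. Comparing the two maps \eqref{eq:BT} gives
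\[
[B_T:B_{T\cup\{2\}}]\,j_{T\cup\{2\}}=n_2(E)j_T.
\]
It follows that $j_{T\cup\{2\}}D_{T\cup\{2\}}$ may be replaced by $n_2(E)j_TD_T$ in \eqref{eq:reg}. Thus $\Reg_M=(1-n_2(E))\Reg_{M'}$, and the assertion for $M'$ implies the assertion for $M$.

Every $p-1$ with $p\in S\setminus\Sm$ is now even. Hence $\Reg_M$ is represented by $j_SD_S\in I^r$. Let $\chi$ be a nontrivial character of $G$, of conductor $d$, and let $T_0$ be the union of $\Sm$ and the set of primes dividing $d$. For $p\in\Sm$, one has $a_p=1$ and $\epsilon_p=0$. Equations \eqref{eq:norm} and \eqref{eq:euler} therefore give
\begin{align*}
\chi(\theta_M)&=\pm Z_{T_0}\prod_{p\in S\setminus T_0}\bigl(p-1-n_p(E^d)\bigr)\\
&=\pm\sum_{T_0\subseteq T\subseteq S}(-1)^{|T\setminus T_0|}\Bigl(\prod_{p\in S\setminus T}(p-1)\Bigr)Z_T.
\end{align*}
Each $Z_T$ has valuation at least $r$ by Corollary~\ref{cor:ZT}. Consequently,
\begin{equation}\label{eq:theta-Z}
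\chi(\theta_M)\equiv Z_S\pmod{2^{r+1}\Z_{(2)}}.
\end{equation}
On the other hand, $\chi(\langle P_i,Q_k\rangle_S-1)$ is $-2$ if $h_\chi(P_i,Q_k)=1$ and is zero otherwise. Thus $v_2(\chi(j_SD_S))\ge r$, with equality exactly when $j_S$ is odd and $h_\chi$ is nondegenerate.

Put $\kappa=1$ if $\Sha(E/\Q)[2]=0$, and $\kappa=0$ otherwise. Corollary~\ref{cor:ZT} and \eqref{eq:theta-Z} show that
\[
v_2\bigl(\chi(\theta_{M,G}-\kappa j_SD_S)\bigr)\ge r+1
\]
for every nontrivial $\chi$. The element $\theta_{M,G}-\kappa j_SD_S$ lies in $I$. By Lemma~\ref{lem:filtration}, it lies in $I^{r+1}$. This is \eqref{eq:main}.
\end{proof}

\section{The order of vanishing}\label{sec:order}

\subsection{Arbitrary levels}
\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
Let $d$ be the conductor of $\chi$, and let $T$ be the union of $\Sm$ and the set of primes dividing $d$. Starting at level $d$, apply \eqref{eq:norm} first to the primes of $\Sm$ not dividing $d$, and then to the remaining prime factors of $M$ with multiplicity. This shows that $\chi(\theta_M)$ is an integer multiple of $Z_T$. If $2\notin T\setminus\Sm$, the bound follows from Corollary~\ref{cor:ZT}, whose proof does not use admissibility of $M$.

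Suppose $2\in T\setminus\Sm$, so that $K$ is ramified at $2$. We may assume $Z_T\ne0$. Define the complexes $\mathcal C(E,L)$ as before, except that at $2$ we take
\[
F_2=\Q_2(\sqrt d),\qquad\fA_2=E(F_2).
\]
These complexes require no splittings. They are still exact in $L$, and Lemma~\ref{lem:low}(a) still holds. Hence so does Proposition~\ref{prop:lower}. The proof of Proposition~\ref{prop:order} again gives $H^0_-=0$ and \eqref{eq:count}. The only factor that changes is
\[
\lambda_2=\#H^1(F_2/\Q_2,E(F_2)\otimes\Z^-)=[E(\Q_2):N_{F_2/\Q_2}E(F_2)].
\]
By Lemma~\ref{lem:volume}, this integer divides $\mu_2$. Therefore
\[
2^{v_2(Z_T)}\ge\#H^1_-\ge2^{d_2(E)+|\Sm|}.
\]

If $r\ge1$, the augmentation of $\theta_M$ vanishes by (C2) and \eqref{eq:norm}, as in Section~\ref{subsec:proof}. Lemma~\ref{lem:filtration} then gives the last assertion.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
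It remains to show that $\theta_{M,G}\in I^r$ for arbitrary $M$ and $r\ge1$. If $E(\Q)[2]=0$, apply Theorem~\ref{thm:vanishing}. Otherwise $2\in R^\times$, so $I^r=I$, and the vanishing of the augmentation suffices.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:two-part}]
Write $G_M=G'\times G''$, with $G'$ an elementary abelian $2$-group and $G''$ of odd order. Let $e\in R[G_M]$ be the idempotent of the trivial character of $G''$. The kernel of $R[G_M]\to R[G']$ is generated by $1-e$. This idempotent belongs to the augmentation ideal, and hence to all its powers. Both assertions of the conjecture for $G_M$ are therefore equivalent to the assertions for $G'$.
\end{proof}

\subsection{Auxiliary primes and sharpness}
\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Put $V=E[2]$ and $s=d_2(E)$. Choose cocycles $\xi_1,\ldots,\xi_s$ representing a basis of $\Sel_2(E/\Q)$. We select auxiliary primes by the argument of \cite[Lemma 3.5]{MR}. Since $H^1(S_3,V)=0$, the restrictions of the $\xi_i$ to $G_{\Q(E[2])}$ are linearly independent homomorphisms. The module $V$ is simple and $\End_{S_3}(V)=\F_2$, so their joint image is $V^s$.

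If $p\nmid2N$ has transposition Frobenius $\gamma$, then $H^1(\Q_p,V)$ has dimension two. The Kummer image of $E$ is the unramified line, which evaluation at Frobenius identifies with $V/(\gamma-1)V$. By Chebotarev's theorem, we can choose such primes $p_1,\ldots,p_s$ with $\loc_{p_i}\xi_k\ne0$ exactly when $i=k$.

Since $-\Delta_E$ is not a square, $\Q(\sqrt{-1})$ is linearly disjoint from $\Q(E[2])$. There are therefore infinitely many primes $p_0\nmid2N$ whose Frobenius has order three on $V$ and for which
\[
d=p_0p_1\cdots p_s\equiv1\pmod4.
\]
Compare the Kummer images of $E$ and $E^d$ in $H^1(\Q_v,V)$. They agree at infinity because $d>0$. At a prime $\ell\nmid d$, the twist is trivial or unramified and $c_\ell(E)$ is odd. In this situation the two images agree and $c_\ell(E^d)$ is odd \cite[Lemma 2.4]{Sun}. At $p_0$, the group $H^1(\Q_{p_0},V)$ is zero. At $p_1,\ldots,p_s$, the two images intersect trivially, since the twist is ramified at an odd prime of good reduction \cite[Lemma 2.11]{MR}.

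Let $W\subseteq H^1(\Q,V)$ be defined by the Kummer conditions of $E$ away from $p_1,\ldots,p_s$, with no condition at those primes. It contains the $2$-Selmer groups of both curves. The localization map $W\to\bigoplus_{i=1}^sH^1(\Q_{p_i},V)$ is injective by the choice of the $p_i$. Its image has dimension $s$ by Poitou--Tate duality \cite[Lemma 3.2]{MR}. Hence $W=\Sel_2(E/\Q)$. Every class in $\Sel_2(E^d/\Q)$ thus lies in both Kummer images at each $p_i$, and so is zero.

By (C2), $L(E^d,1)\ne0$, and $\Sha(E^d/\Q)$ has odd order. For $p\mid d$, inertia acts as $-1$ on $E^d[2^\infty]$. The $2$-part of $\mu_p$ is therefore $\#E^d(\Q_p)[2^\infty]=\#E(\Q_p)[2]$. This is $1$ for $p_0$ and $2$ for each other $p_i$. Formula \eqref{eq:twisted-BSD} gives $v_2(\chi_d(\theta_d))=s$.

Under the additional hypotheses, $s=r$. Then $\theta_{d,G}\notin I^{r+1}$ by Lemma~\ref{lem:filtration}, and Theorem~\ref{thm:main} shows that both sides of \eqref{eq:main} are nonzero.
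\end{proof}

\section{A rank-two example with one ramified prime}\label{sec:example}
Take the curve of conductor $389$,
\[
E:\quad y^2+y=x^3+x^2-2x,
\]
and let $M=5$. Then $G_5=\{1,\sigma\}=\Gal(\Q(\sqrt5)/\Q)$. The curve has rank two, trivial torsion, and $d_2(E)=2$ \cite{Cremona}, so $\Sha(E/\Q)[2]=0$. Its only bad fiber has type $I_1$, and $n_5(E)=9$. Hence $j_{\{5\}}$ is odd.

For a nonzero point $P\in E(\Q)$, let $\delta(P)^2$ be the denominator of $x(P)$. The theorem of the cube expresses a fiber of $\cP$ as an alternating product of four fibers of $\mathcal O([O])$. Since all rational points lie in the identity component at every prime, Definition~\ref{def:pairing} becomes
\[
\langle P,Q\rangle_{\{5\}}=\frac{\delta(P'+P+Q)\,\delta(P')}{\delta(P'+P)\,\delta(P'+Q)}\in(\Z/5\Z)^\times/\{\pm1\},
\]
for any $P'\in E(\Q)$ such that the four integers are prime to $5$.

Put $P_1=(0,0)$ and $P_2=(1,0)$. The points $P_1\pm P_2$, $2P_1$, $2P_2$, and $2P_1-P_2$ are integral, while
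\[
x(2P_1+P_2)=\tfrac54,\quad x(P_1+2P_2)=\tfrac19,\quad x(3P_1+P_2)=-\tfrac{14}{25},\quad x(3P_2)=\tfrac{56}{25}.
\]
Thus $Q_1=3P_1+P_2$ and $Q_2=3P_2$ belong to $B_{\{5\}}$. The four pairings are as follows.
\begin{center}
\begin{tabular}{@{}lcccc@{}}
\toprule
$(P,Q)$ & $(P_1,Q_1)$ & $(P_2,Q_1)$ & $(P_1,Q_2)$ & $(P_2,Q_2)$\\
\midrule
$P'$ & $-2P_1$ & $-2P_1$ & $-P_2$ & $-2P_2$\\
Quotient of denominators & $2$ & $3$ & $3$ & $1$\\
$\langle P,Q\rangle_{\{5\}}$ & $\sigma$ & $\sigma$ & $\sigma$ & $1$\\
\bottomrule
\end{tabular}
\end{center}
The matrix of $h_{\chi_5}$ on these points is $\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$. It is invertible, so the points give bases modulo $2$ and the regulator is nonzero. Theorem~\ref{thm:main} gives
\[
\theta_5\equiv(\sigma-1)^2\pmod{I^3}.
\]
Equivalently, as Corollary~\ref{cor:ZT} shows directly, $\sqrt5\,L(E,\chi_5,1)/\Omega_E$ has $2$-adic valuation exactly two.

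\appendix

\section{Local volumes at ramified primes}\label{app:volume}
The following comparison of Haar measures is of the kind used by Kramer--Tunnell \cite{KT}. It includes $p=2$ and all reduction types.

\begin{lemma}\label{lem:volume}
Let $p\mid d$, put $K_p=\Q_p(\sqrt d)$, and let $\mathcal O$ be its ring of integers. Then
\[
\mu_p=[E(\Q_p):N_{K_p/\Q_p}E(K_p)]\cdot[E(K_p):\cE(\mathcal O)].
\]
If $E$ has split multiplicative reduction at $p$, then $\mu_p=4$ if $\chi_p(q_p)=1$, and $\mu_p=2$ otherwise.
\end{lemma}
\begin{proof}
Write $N$ for the norm from $K_p$ to $\Q_p$, and consider the exact sequence of compact $p$-adic Lie groups
\[
0\longrightarrow E^d(\Q_p)\longrightarrow E(K_p)\longrightarrow NE(K_p)\longrightarrow0.
\]
The differential $\omega_E$ identifies its sequence of Lie algebras with
\[
0\longrightarrow\Q_p\sqrt d\longrightarrow K_p\xrightarrow{\ \mathrm{Tr}\ }\Q_p\longrightarrow0.
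\]
Give $\Z_p\sqrt d$, $\mathcal O$, and $\Z_p$ volume one. The resulting measures on the outer groups are $|\omega_d|_p$ and $|\omega_E|_p$.

These three measures are compatible with the exact sequence. Indeed, for odd $p$, the trace on $\mathcal O$ has kernel $\Z_p\sqrt d$ and image $\Z_p$. For $p=2$, one has $\mathcal O=\Z_2[\sqrt d/2]$, so the kernel has volume $2$ and the image has volume $1/2$. Therefore
\[
\vol E(K_p)=\mu_p\cdot\vol NE(K_p).
\]
The rings $\mathcal O$ and $\Z_p$ have the same residue field, and $\cE$ is smooth. Hence
\[
\vol\cE(\mathcal O)=\frac{\#\cE(\F_p)}p=\vol E(\Q_p).
\]
Dividing the two identities gives the first assertion.

In the split multiplicative case, $\omega_E$ remains minimal over $K_p$ and the number of components doubles. Thus $[E(K_p):\cE(\mathcal O)]=2$. The other index is $[\Q_p^\times:q_p^\Z NK_p^\times]$, which is $2$ if $q_p$ is a norm and $1$ otherwise.
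\end{proof}

\end{document}
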